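# A complete Mayer theorem for K3^[2]-type varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the big and nef line bundles with base points on all irreducible symplectic varieties of K3$^{[2]}$-type. They form two families, analogous to unigonal and hyperelliptic K3 surfaces. An ample line bundle with base points but no fixed divisor is always Rieß's example on the Hilbert square of a double plane. We deduce that the third power of every ample line bundle is very ample.

## 1. Introduction

This article determines which big and nef line bundles on a K3$^{[2]}$-type variety have base points. No genericity assumption is made.

The model is the theory of K3 surfaces. By Mayer [May72], a big and nef line bundle $H$ on a K3 surface has base points exactly when $H\cdot e=1$ for some isotropic class $e$. By Saint-Donat [SD74], $3H$ is very ample if $H$ is ample. Rieß generalized the description of fixed divisors to higher dimensions.

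**Proposition 1.1** ([Rie18, Proposition 8.1]). *A big and nef line bundle $L$ on a K3$^{[n]}$-type variety has a fixed divisor if and only if $L=ke+F$, where $k\ge2$, the class $e$ is movable and isotropic, and $F$ is a prime divisor of negative square with $(e,F)=1$. The fixed divisor is then $F$.*

In [Rie19], she treated the Hilbert square of a very general K3 surface of degree two, and found an ample line bundle whose base locus is a plane. She also proved that the generic polarization of K3$^{[2]}$-type is base point free. Further generic results are in [Deb18, Var22, Pil26], and fixed divisors are studied further in [AH25]. For an arbitrary ample $L$ on a K3$^{[2]}$-type variety, Kawamata's theorem [Kaw97] gives base point freeness of $5L$.

Let $L$ be big and nef on a K3$^{[2]}$-type variety $X$. We call $L$

- *unigonal* if $(L,e)=1$ for some $e\in \mathrm{NS}(X)$ with $q(e)=0$;
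- *hyperelliptic* if a birational map $X\dashrightarrow S^{[2]}$ takes $L$ to $H-\delta$, where $H$ is a base point free line bundle on a K3 surface $S$, $H^2\ge4$, and $|H|$ defines a map of degree two.

Here $2\delta$ is the class of the Hilbert–Chow divisor.

**Theorem 1.2.** *A big and nef line bundle on a K3$^{[2]}$-type variety has base points if and only if it is unigonal or hyperelliptic.*

**Corollary 1.3.** *An ample line bundle $L$ on a K3$^{[2]}$-type variety $X$ is base point free except in the following two cases.*

1. *$L=ke+F$ with $k\ge3$, where $|e|$ is a Lagrangian fibration and $F$ is a prime divisor with $q(F)=-2$ and $(e,F)=1$. The base scheme is $F$.*
2. *$X=S^{[2]}$ for a double cover $S\to\mathbb P^2$ branched along a smooth sextic, and $L=2H_0-\delta$, where $H_0$ is the pullback of a line. The base locus is the plane of fibres of the cover.*

For example, every polarization of square $2$ is base point free. So is every polarization of divisibility $2$ and square different from $6$.

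**Theorem 1.4.** *Let $L$ be a big and nef line bundle on a K3$^{[2]}$-type variety. Then $mL$ is base point free for $m\ge2$. If $L$ is ample, then $mL$ is very ample for $m\ge3$. Both bounds are optimal.*

Section 2 collects known facts, and Section 3 treats the two families. Section 4 proves Theorem 1.2 for moduli spaces of stable objects on twisted K3 surfaces and cubic fourfolds. The other varieties have no Hodge classes of small square. In Section 5 we show that they contain no surfaces of small degree except planes. Section 6 then completes the proof, by deformation if $q(L)\le8$ and by multiplier ideals if $q(L)\ge10$. Very ampleness is proved in Section 7.

## General conventions

We work over $\mathbb C$. Throughout, $X$ is a projective variety of K3$^{[2]}$-type, $L$ is big and nef, and $\ell=q(L)$. "Free" means base point free. A *model* of $X$ is a birational irreducible symplectic variety. A *plane* is a subvariety isomorphic to $\mathbb P^2$.

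## 2. Basic properties of K3^[2]-type varieties

### 2.1. Lattices

Let $\Lambda=H^2(X,\mathbb Z)$, with the Beauville–Bogomolov–Fujiki form $q$. One has $[\Lambda^\vee:\Lambda]=2$ and $\int\alpha^4=3q(\alpha)^2$. The bundle $L$ is semiample, has no higher cohomology, and satisfies $h^0(L)=\binom{\ell/2+3}{2}$. We often use the Hodge index inequality $(L,\gamma)^2\ge\ell\, q(\gamma)$ on $\mathrm{NS}(X)_{\mathbb R}$.

Write $\Lambda=v^\perp$ in the Mukai lattice $\widetilde\Lambda$, where $q(v)=2$ and $v$ has type $(1,1)$. Let $N\subset\widetilde\Lambda$ be the lattice of Hodge classes, and put
$$\operatorname{pr}(a)=a-\tfrac12(a,v)v,\qquad \Gamma=\operatorname{pr}(N)=\Lambda^\vee\cap \mathrm{NS}(X)_{\mathbb Q}.$$
Classes of curves lie in $\Gamma$. For $\gamma,\gamma'\in\Gamma\smallsetminus\mathrm{NS}(X)$ one has $q(\gamma)\in2\mathbb Z-\frac12$ and $(\gamma,\gamma')\in\mathbb Z+\frac12$.

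### 2.2. Cones and birational models

A *wall class* is a class $\gamma\in\Gamma$ with $-\frac52\le q(\gamma)<0$. We use the following results [HT09, Mar11, Mon15, WW03].

- The walls $\gamma^\perp$ are locally finite in the positive cone, and the ample cone is one of the resulting chambers.
- A prime divisor of negative square has class $\alpha$ or $2\alpha$, with $q(\alpha)=-2$. The closed movable cone is a fundamental domain for the reflections in these classes.
- The chambers in the movable cone are the ample cones of the models. Adjacent models differ by the Mukai flop of all planes whose lines are orthogonal to the common wall. The exceptional locus of a small contraction is a disjoint union of planes.
- (Torelli.) A Hodge isometry taking an ample class to an ample class comes from an isomorphism. If a Hodge isometry matches two big movable classes, then so does a birational map.

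If $L$ is nef on two models, its pullbacks to a common resolution agree by the negativity lemma. So it is free on one model if and only if it is free on the other.

## 3. The two families with base points

**Proposition 3.1.** *A unigonal $L$ has a fixed divisor. If it is ample, it is as in Corollary 1.3(1), and $L-e$ is big and nef.*

*Proof.* Reflect $e$ in a prime divisor on which it is negative. This cannot increase the positive integer $(L,e)$, and it lowers the degree of $e$ against an ample class. So we may assume that $e$ lies in the closed movable cone. By [Mat17], $|e|$ is a Lagrangian fibration on some model. As $L^2e^2=2$, the bundle $L$ is a principal polarization on the general fibre. The theta divisors sweep out a fixed divisor.

Now let $L$ be ample and write $L=ke+F$ as in Proposition 1.1. Then $q(F)=-2$ and $k-2=(L,F)>0$. For $L'\in\{L,2e+F\}$, projecting $\gamma\in\Gamma$ to $\langle e,F\rangle$ gives
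$$q(\gamma)\le2(\gamma,e)(\gamma,L')-q(L')(\gamma,e)^2 .$$
Thus no wall class has strictly opposite signs on $e$ and $L'$. Taking $L'=L$ shows that $e$ is nef, hence free by [Mat17]. Taking $L'=2e+F$ shows that $2e+F$ is nef. ∎

The next proposition extends the use of tautological bundles in [Rie19]. Let $H$ be free on a K3 surface $S$, with $H^2\ge4$. Let $S\to\bar S$ contract the curves orthogonal to $H$.

**Proposition 3.2.** *There is a model $X_1$ of $S^{[2]}$ on which $H-\delta$ is nef and the natural map $\pi\colon X_1\dashrightarrow\operatorname{Hilb}^2(\bar S)$ is a morphism. The base locus of $H-\delta$ on $X_1$ is the preimage of the set of subschemes not separated by $|H|$. It is non-empty exactly when $|H|$ has degree two.*

*Proof.* The sections $\bigwedge^2H^0(H)$ of $\det H^{[2]}=H-\delta$ have no fixed divisor on $S^{[2]}$. So $H-t\delta$ is movable for $0\le t\le1$. Choose $X_1$ on which it is nef for small $t>0$.

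Suppose $H-\delta$ is not nef on $X_1$. Then there is a wall class $c-j\delta/2$ with $c\in\mathrm{NS}(S)$ and $0<H\cdot c<j$. This gives $(j^2-5)/2\le c^2\le(j-1)^2/4$. Hence $j=2$, $c^2=0$ and $H\cdot c=1$, contradicting the freeness of $H$.

Let $U\subset S^{[2]}$ be the Hilbert square of the smooth locus of $\bar S$. Let $Y$ be the normalization of its closure in $\operatorname{Hilb}^2(\bar S)$. Then $Y\smallsetminus U$ has codimension at least two.

For $m\gg0$, the space $\bigwedge^2H^0(mH)$ generates $M_m=\det(mH)^{[2]}$ and embeds $\operatorname{Hilb}^2(\bar S)$. On a common resolution of $X_1$ and $Y$ we therefore have $mH-\delta=M_m+G$ with $G\ge0$. Restriction to $U$ embeds $H^0(X_1,k(mH-\delta))$ into $H^0(Y,kM_m)$. So $kG$ is a fixed divisor for all $k$. Since $mH-\delta$ is semiample, $G=0$.

Thus $\pi$ is a morphism, and $\pi^*M_1=H-\delta$ by linearity in $m$. A dimension count gives $H^0(H-\delta)=\bigwedge^2H^0(H)$, which identifies the base locus. Finally, $|H|$ either has degree two or embeds $\bar S$ [SD74]. ∎

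In particular, hyperelliptic line bundles have base points.

**Corollary 3.3.** *Theorem 1.2 holds for $L$ if some $\gamma\in\Gamma$ satisfies $q(\gamma)=-\frac12$ and $|(L,\gamma)|\le1$.*

*Proof.* Choose the sign so that $j=(L,\gamma)\in\{0,1\}$, and put $\delta=2\gamma$. Then $\Lambda=H^2(S,\mathbb Z)\oplus\mathbb Z\delta$ for a K3 surface $S$. We have $L=H-j\delta$, and we may take $H$ nef on $S$.

If $H$ has base points, then $L$ is unigonal. Otherwise Torelli identifies $(X,L)$ birationally with $(S^{[2]},H-j\delta)$. For $j=0$ this bundle is generated by the sections $s\boxtimes s$. For $j=1$, apply Proposition 3.2. ∎

Call $L$ *ordinary* if it is not unigonal and there is no class $\gamma$ as in Corollary 3.3. Theorem 1.2 is reduced to the following statement, proved in Sections 4–6.

**Theorem 3.4.** *Every ordinary $L$ is free.*

*Proof of the implication Theorem 1.2 ⇒ Corollary 1.3.* By Proposition 3.1, it remains to consider an ample hyperelliptic $L$. By [SD74], either $H\cdot f=2$ for an elliptic curve $f$, or $H=2H_0$ with $H_0$ free of square $2$. In the first case $f-\delta$ is a wall class orthogonal to $L$, which is impossible. A $(-2)$-curve orthogonal to $H$ is excluded for the same reason. So $\bar S=S$, and Proposition 3.2 gives case (2). ∎

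## 4. Base point freeness via moduli of stable objects

We say that $X$ is *of moduli type* if $N$ contains a non-zero isotropic vector or $\Gamma$ contains a class of square $\frac32$.

**Proposition 4.1.** *Theorem 3.4 holds if $X$ is of moduli type.*

We use determinantal sections, as Faltings and Le Potier did for curves. A common zero of these sections will produce too many rational curves through one point. We detect this with two-forms, in the spirit of Mumford's theorem on zero-cycles.

### 4.1. The setting

If $N$ is isotropic, then $\widetilde\Lambda$ is the Mukai lattice of the derived category $\mathcal D$ of a twisted K3 surface [Huy17].

Otherwise $N$ contains $A_2$. The period avoids the Hassett divisors $\mathcal C_2$ and $\mathcal C_6$, because $N$ is isotropic on them. By [Laz10, Loo09], $\widetilde\Lambda$ is then the Mukai lattice of the Kuznetsov component $\mathcal D$ of a smooth cubic fourfold. In this case all big and nef bundles are ordinary, so we may assume that $L$ is primitive.

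In both cases the Serre functor is $[2]$ and $\chi=-(\ ,\ )$. We use the following from [BM14, BLMS23, BL+21].

- A correctly oriented positive plane in $N_{\mathbb R}$ that is orthogonal to no $(-2)$-class is the central charge of a stability condition.
- For generic stability, the stable objects of class $L$ form a non-empty smooth space of dimension $\ell+2$.
- For generic stability, the stable objects of class $v$ form a K3$^{[2]}$-type variety with $H^2=v^\perp$. The Bayer–Macrì class on it is ample.

Fix an ample class $\omega$ on $X$. After changing the identification of lattices by the reflection in $v$ if necessary, we obtain a stability condition $\sigma$ with central charge
$$a\mapsto-(a,\omega)+i(a,v).$$
For objects of its heart, call $(a,v)$ the *rank*. Objects of rank zero have phase $1$ and are called *torsion*. Torsion free objects of rank one are stable.

A strictly semistable object of class $v$ would give a wall class orthogonal to $\omega$, so there is none. Torelli now gives $X\cong M_\sigma(v)$, with $\omega$ a positive multiple of the Bayer–Macrì class. For a family $\mathcal E$ over $\mathbb P^1$, put
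$$\kappa(\mathcal E)=R\Gamma(\mathbb P^1,\mathcal E(-1))[1].$$
If all members are stable of class $v$, then $\operatorname{pr}\kappa(\mathcal E)$ is the class of the induced curve in $X$.

A family $\mathcal F$ of objects over a smooth variety $T$ carries Mukai's two-form $\tau_{\mathcal F}$. It is the pullback of the Serre pairing on $\operatorname{Ext}^1$ by the Kodaira–Spencer map. It is a Künneth component of the Chern character [HL10, §10; KM09], hence additive in exact triangles of families. For stable objects of class $a$, its rank is at most $q(a)+2$.

We freely replace $T$ by a variety étale over it. Constructions over the geometric generic point can therefore be made in families.

### 4.2. Two lemmas

Call $\gamma\in\Gamma$ *positive* if $q(\gamma)\ge-\frac52$ and $(\gamma,\omega)>0$. Then $(L,\gamma)\ge0$. Let $\mu(\gamma)$ be whichever of $q(\gamma)+2$ and $q(\gamma)+\frac52$ is an even integer. If $a$ has rank $0$ or $1$, then $\mu(\pm\operatorname{pr}a)=q(a)+2$.

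For ordinary $L$ and positive $\gamma$ we have
$$\mu(\gamma)>(L,\gamma)\ \Longrightarrow\ q(\gamma)\ge\tfrac32. \tag{4.1}$$
Indeed, $\mu(\gamma)=0$ if $q(\gamma)\le-2$, and $\mu(\gamma)=2\le(L,\gamma)$ if $q(\gamma)\in\{-\frac12,0\}$.

**Lemma 4.2.** *Let $L$ be ordinary. Let $\gamma_1,\dots,\gamma_r$ be positive classes with $\sum(L,\gamma_i)\le\ell$ and $\sum\mu(\gamma_i)\ge\ell+2$. Then either some $\gamma_i$ equals $L$, or $\ell=6$ and two of the $\gamma_i$ equal $L/2$.*

*Proof.* Put $n_i=(L,\gamma_i)$. Suppose first that $\mu(\gamma_i)\ge n_i+2$ for some $i$. Then
$$n_i^2/\ell\ge q(\gamma_i)\ge\max(\tfrac32,\ n_i-\tfrac12).$$
So $n_i\ge2$ and $n_i(\ell-n_i)\le\ell/2$, which forces $n_i=\ell$. The class $\gamma_i-L$ is orthogonal to $L$ and has square at least $-\frac12$. It vanishes because $L$ is ordinary.

Otherwise two indices satisfy $\mu(\gamma_i)=n_i+1$. The smaller of the two $n_i$ is at most $\ell/2$, so
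$$\max(\tfrac32,\ n_i-\tfrac32)\le q(\gamma_i)\le n_i^2/\ell\le n_i/2 .$$
This gives $n_i=3$, $\ell=6$ and $\gamma_i=L/2$. The same then holds for the other index. ∎

**Lemma 4.3.** *Fix a stable object $E$ of class $v$ and a family over $T$ of exact sequences $0\to K\to E\to Q\to0$. Assume that $\dim\operatorname{Ext}^1(Q,K)\ge2$ and that all non-split extensions of $Q$ by $K$ are torsion free.*

*Then there are families $B_1,\dots,B_r$ of stable rank one objects such that the classes $\gamma_i=-\operatorname{pr}B_i$ are positive and*
$$\operatorname{pr}Q=\gamma_0+\gamma_1+\dots+\gamma_r,\qquad \tau_Q=-\sum\tau_{B_i}.$$
*Here $\gamma_0$ is zero or the class of an effective curve. If $r\ge1$, then $B_1$ is a quotient of a non-split extension of $Q$ by $K$. If moreover $\gamma_0=0$, then $B_r$ is a subobject of $E$ with stable quotient.*

*Proof.* A pencil of extensions through $E$ gives a family over $T\times\mathbb P^1$,
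$$0\to K\to\mathcal E\to Q\boxtimes\mathcal O(-1)\to0,$$
with $\kappa(\mathcal E)=Q$. Its general member is stable. So there is a family $\mathcal E^s$ of stable objects that agrees with $\mathcal E$ generically. Let $g\colon T\times\mathbb P^1\to X$ be the induced map, and let $\gamma_0$ be the class of the curves $g_t$.

We pass from $\mathcal E$ to $\mathcal E^s$ by Langton's modifications, over the geometric generic point of $T$. An unstable member has a Harder–Narasimhan sequence $0\to A\to\mathcal E_p\to B\to0$ with stable factors of rank one. Let $\mathcal E'$ be the kernel of $\mathcal E\to B$. Its member at $p$ is an extension $0\to B\to\mathcal E'_p\to A\to0$, hence torsion free. Moreover $[\kappa(\mathcal E)]=[\kappa(\mathcal E')]-[B]$.

The procedure stops. Near $p$ there are maps $\mathcal E^s\to\mathcal E\to\mathcal E^s$ whose composition is a power $z^n$ of a local coordinate. Comparing phases, the first map lifts to $\mathcal E'$, and the second becomes divisible by $z$ on $\mathcal E'$. So $n$ drops at each step, and $\mathcal E_p$ is stable when $n=0$.

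It remains to show that $\tau_{\kappa(\mathcal E^s)}=0$. Two-forms on $T\times\mathbb P^1$ come from $T$, and $g$ contracts the section corresponding to $E$. So the image of $g$ is isotropic for the symplectic form. A smooth projective model $\Sigma$ of the image is therefore a point, $\mathbb P^1$, or a birationally ruled surface.

After shrinking $T$, the map $g$ lifts to $\Sigma$. Since $\operatorname{Br}(\Sigma)=0$, there is a universal family $\mathcal U$ over $\Sigma$. Thus $\kappa(\mathcal E^s)=R\Gamma(\Sigma,\mathcal U\otimes G)$ for a family $G$ of complexes on $\Sigma$.

Over the geometric generic point, the K-class of $G$ is a combination of constant classes, points, and fibres of the ruling. These contribute families pulled back from a point, from $\Sigma$, or from a curve. None of these spaces carries a non-zero two-form, so additivity gives the claim. ∎

### 4.3. Proof of Proposition 4.1

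*Step 1: stable objects of class $L$.* Take a generic stability condition close to $\sigma$. It yields a family $F$ of $\sigma$-semistable objects of class $L$ over a smooth $T$ of dimension $\ell+2$, with bijective Kodaira–Spencer map. So $\tau_F$ has rank $\ell+2$.

The Jordan–Hölder factors of the general member have positive classes $c_i\in\mathrm{NS}(X)$ with sum $L$. Additivity gives $\ell+2\le\sum\mu(c_i)$. The $c_i$ have even square, so Lemma 4.2 shows that one of them is $L$. We may therefore assume that all members are $\sigma$-stable. Having phase $1$, they are simple objects of the heart.

*Step 2: a base point gives pencils.* For $E\in X$, comparing phases shows that $\operatorname{Ext}^i(E,F)=0$ unless $i\in\{0,1\}$. Also $\chi(E,F)=0$. Hence $R\mathrm{Hom}(E,F)$, with $E$ varying, has a determinant section that vanishes exactly where $\operatorname{Hom}(E,F)\neq0$. If this section is non-zero, its divisor has class $\pm L$, hence $L$.

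Suppose $E$ is a base point of $L$. Then $\operatorname{Hom}(E,F)\ne0$ for all members $F$. Shrink $T$ so that its dimension is constant, and choose a family of non-zero maps $f\colon E\to F$. They are surjective. Let $K$ be the kernel.

The map $f$ extends along every first order deformation of $F$. So $\xi\circ f=0$ for all $\xi\in\operatorname{Ext}^1(F,F)$. By Serre duality, $f_*\colon\operatorname{Ext}^1(F,E)\to\operatorname{Ext}^1(F,F)$ is zero. Therefore
$$\dim\operatorname{Ext}^1(F,K)=1+\dim\operatorname{Ext}^1(F,E)=1+\dim\operatorname{Hom}(E,F)\ge2 .$$
Non-split extensions of $F$ by $K$ are torsion free, since $F$ is simple.

Lemma 4.3 now gives $L=\gamma_0+\sum\gamma_i$ with $\ell+2\le\sum\mu(\gamma_i)$. For $i\geq1$ we have $\gamma_i\notin\mathrm{NS}(X)$. By Lemma 4.2 and positivity on $\omega$, we get $\ell=6$, $r=2$, $\gamma_0=0$ and $\gamma_1=\gamma_2=L/2$. Both forms $\tau_{B_i}$ then have rank $4$.

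*Step 3: the last case.* With $B=B_2$ we have a family $0\to B\to E\to A\to0$, where $A$ is stable and $\tau_A=-\tau_B$ has rank $4$. The Kodaira–Spencer map of $A$ factors through $\operatorname{Hom}(B,A)$, so this space has dimension at least $4$. Since $\chi(B,A)=1$, we get $\dim\operatorname{Ext}^1(A,B)\ge3$.

Apply Lemma 4.3 again. It gives $L/2=\gamma_0'+\sum\gamma_i'$ with $\sum\mu(\gamma'_i)\ge4>(L,L/2)$. By (4.1) and the Hodge index inequality, some $\gamma_i'$ equals $L/2$. It is then the only summand.

So a non-split extension of $A$ by $B$ has a stable subobject $A'$ of the same class as $A$. The phase of $A'$ exceeds that of $B$, so $A'\to A$ is non-zero, hence an isomorphism. This splits the extension, a contradiction. ∎

## 5. The geometry of the remaining varieties

In this section and the next, $X$ is not of moduli type. Then no non-zero $\gamma\in\Gamma$ has square $\frac32$, or square $-2r^2$ with $r\in\mathbb Q$. The possible squares lie in
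$$\{2,\tfrac72,4,\dots\}\cup\{-\tfrac52,-4,\dots\}. \tag{5.1}$$
In particular, every chamber of the positive cone is the ample cone of a model. By Meyer's theorem $N$ has rank at most $4$, so the Picard number $\rho$ is at most $3$.

### 5.1. Lattices and planes

**Lemma 5.1.** *A rank two sublattice of $\Gamma$ has $|\det|\ge8$ if it is indefinite, and $\det>4$ if it is negative definite. If $\rho=3$, then $|\det\Gamma|\ge16$.*

*Proof.* Take a reduced Gram matrix $\left(\begin{smallmatrix}a&b\\b&c\end{smallmatrix}\right)$, so that $2|b|\le|a|\le|c|$. In the definite case $\det\ge\frac34ac>4$. In the indefinite case $ac<0$, and $|\det|<8$ forces $\{a,c\}=\{2,-\frac52\}$ and $b\in\{0,\pm1\}$. The lattice then represents $-\frac12$ or $\frac32$, which is excluded.

Let $\rho=3$. By Hasse–Minkowski, $N$ is anisotropic over some $\mathbb Q_p$. For every such $p$, the number $\det N=2|\det\Gamma|$ is a $p$-adic square divisible by $p^2$. If $\det N<32$, then $\det N\in\{4,9,16,25\}$ and $p$ is unique. But a quaternary form of square determinant is similar to the norm form of a quaternion algebra. So it is anisotropic at an even number of places, a contradiction. ∎

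For a surface $\Sigma\subset X$, define a self-adjoint operator $A$ on $\Lambda_{\mathbb Q}$ by
$$B(\alpha,\beta):=\alpha\beta\cdot\Sigma=(A\alpha,\beta).$$
Then $A\Lambda\subset\Lambda^\vee$.

Recall that $H^4(X,\mathbb Q)=\operatorname{Sym}^2\Lambda_{\mathbb Q}$ and $c_2(X)=\frac65q^\vee$. View $[\Sigma]$ as a self-adjoint operator $s$. The Fujiki relation reads $A=2s+\operatorname{tr}s$. Hence
$$\Sigma\cdot\Sigma'=\tfrac12\operatorname{tr}(AA')-\tfrac1{50}\operatorname{tr}A\operatorname{tr}A',\qquad c_2\cdot\Sigma=\tfrac65\operatorname{tr}A. \tag{5.2}$$
For a plane with line class $R$ one has $B=R\otimes R$ and $q(R)=-\frac52$ [HT09].

**Lemma 5.2.** *Let $R\ne\pm R'$ be wall classes and $b=(R,R')$. Then $|b|=\frac12$ or $|b|\ge\frac92$. In the first case, planes with line classes $R$ and $R'$ are disjoint. In the second case, every $\alpha\perp R$ in the positive cone satisfies*
$$(\alpha,R')^2\ge(\tfrac25b^2-\tfrac52)\,q(\alpha).$$

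*Proof.* Change signs so that $b>0$. For $b=\frac32$ and $b=\frac52$, the class $R+R'$ has square $-2$ and $0$ respectively. For $b=\frac72$, the class $2R+R'$ has square $\frac32$. So these values do not occur.

The two planes have no common curve, and their intersection number is $\frac12(b^2-\frac14)$ by (5.2). This gives disjointness. The last claim is the Hodge index inequality for $\alpha$ and $R'+\frac25bR$. ∎

### 5.2. Degrees of surfaces

**Proposition 5.3.** *If $\Sigma\subset X$ is an irreducible surface and not a plane, then $L^2\cdot\Sigma>3.3\,\ell$.*

This follows from the next two lemmas.

**Lemma 5.4.** *If the proposition fails, there is a surface on some model whose operator $A$ is diagonalizable with eigenvalues in $[0,\lambda]$, where $0<\lambda\le3.3$. Moreover $A\alpha=\lambda\alpha$ for some $\alpha\in\mathrm{NS}(X)_{\mathbb R}$ with $q(\alpha)>0$.*

*Proof.* Let $\lambda$ be the infimum of $\alpha^2\cdot\Sigma/q(\alpha)$ over all models, all irreducible surfaces $\Sigma$ other than planes, and all big and nef real classes $\alpha$.

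*The infimum is attained.* The group $\operatorname{Bir}(X)$ has a rational polyhedral fundamental domain [Mar11, §6], and this domain has no isotropic rays. Cut it into finitely many rational simplicial cones, each in a closed chamber. On such a cone, with integral generators $H_i$, the function $\alpha^2\cdot\Sigma$ depends monotonically on the non-negative integers $H_iH_j\cdot\Sigma$. By Dickson's lemma, finitely many surfaces suffice.

Let $(\Sigma,\alpha)$ attain the infimum. Then $\lambda>0$, because the contraction of the face containing $\alpha$ is small and so contracts only planes.

*Choice of the model.* The classes of two walls through $\alpha$ span a negative definite lattice, so they have $|b|=\frac12$. Three lines in a Euclidean plane cannot meet pairwise at the angle $\arccos\frac15$. So at most two walls pass through $\alpha$. The chambers around $\alpha$ are obtained by flopping the corresponding disjoint planes.

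The transform of $\Sigma$ is not a plane on any of these models. Otherwise it would meet one of the flopped planes, and Lemma 5.2 would give $\lambda\ge5.6$.

Consider a flop with line class $R$. On the blow-up, with exceptional divisor $E$, the two pullbacks of a class $\beta$ differ by $(\beta,R)E$. Their restrictions to $E$ depend only on $(\beta,R)$. So the flop adds a multiple of $R\otimes R$ to $B$, and the multiple depends only on a neighbourhood of the flopped locus.

Perform exactly those flops for which this multiple is positive. The resulting form $B$ dominates the forms of all chambers around $\alpha$. Hence $B-\lambda q$ is non-negative near $\alpha$ and vanishes at $\alpha$. It is therefore positive semidefinite on $\mathrm{NS}(X)_{\mathbb R}$. Thus $A\alpha=\lambda\alpha$, and the other eigenvalues on $\mathrm{NS}(X)_{\mathbb R}$ are at most $\lambda$.

*The remaining bounds.* The operator $A$ preserves the Hodge decomposition. It is diagonalizable on the negative definite space $\alpha^\perp\subset H^{1,1}(X,\mathbb R)$. Its eigenvalues there are non-negative, by the Hodge index theorem on a resolution of $\Sigma$.

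Let $\beta$ be a real transcendental $(1,1)$-eigenvector with eigenvalue $a$, and let $\alpha'$ be ample. Then $\alpha'+t\beta$ is Kähler as long as its square is positive [Bou01]. Its volume on $\Sigma$ is positive, which gives $a\,q(\alpha')\le B(\alpha',\alpha')$.

The eigenvalue on $H^{2,0}$ satisfies the same bound, by Wirtinger's inequality as in [Ver95]. Indeed, for the hyperkähler metric with $[\omega_I]=\alpha'$ one has $0\le\omega_J^2\le\omega_I^2$ pointwise on $\Sigma$. Now let $\alpha'$ tend to $\alpha$. ∎

**Lemma 5.5.** *No surface has an operator as in Lemma 5.4.*

*Proof.* The polynomial $2\det(t-A)$ has integer coefficients. Together with (5.2), this gives
$$\operatorname{tr}A\in\tfrac52\mathbb Z. \tag{5.3}$$
The transcendental Hodge structure $T$ is irreducible of dimension $23-\rho$. So the minimal polynomial $\chi$ of $A|_T$ is irreducible. The eigenvalue on $H^{2,0}$ also occurs on $H^{0,2}$, so $\chi^2$ divides $\det(t-A)$. By Gauss's lemma, $\chi\in\mathbb Z[t]$.

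By Kronecker's theorem, the largest root of $\chi$ is $2+2\cos(2\pi/n)$, where $2\le n\le7$ because $\lambda\le3.3$. So $\chi$ is the cubic for $n=7$, or $t^2-3t+1$, or $t-a$ with $a\in\{0,1,2,3\}$.

Let $V\subset\mathrm{NS}(X)_{\mathbb Q}$ be the image of $\chi(A)$, and put $\Delta=|\det(\Gamma\cap V)|$. The orthogonal projection of $\Lambda$ to $V$ is $(\Gamma\cap V)^\vee$. If $\chi$ is linear, then $\chi(A)\Lambda\subset\Gamma$, so $\det\chi(A)|_V$ is a non-zero integer multiple of $\Delta$. If $\chi$ is quadratic, the inclusion holds on a sublattice of index at most two, so $|\det\chi(A)|_V|\ge\Delta/2$.

*Case 1: $\chi$ is cubic.* Then $\rho=2$, $\operatorname{tr}A|_T=35$ and $\lambda>3.24$. By (5.3), the other eigenvalue on $\mathrm{NS}(X)$ is $5-\lambda$. The product $\lambda(5-\lambda)$ must lie in $\frac12\mathbb Z$. But it lies between $5.6$ and $5.8$.

*Case 2: $\chi=t^2-3t+1$.* Then $\rho$ is odd and $\lambda>2.6$. For $\rho=1$, the trace $33+\lambda$ violates (5.3).

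Let $\rho=3$. Since $|\chi|<2$ on $[0,3.3]$, Lemma 5.1 excludes $\dim V=3$. So both roots of $\chi$ are eigenvalues on $\mathrm{NS}(X)$. By (5.3), the third eigenvalue is $2$. Its eigenline $V$ is negative, which gives $1=|\chi(2)|\ge\frac54$.

*Case 3: $\chi=t-a$.* Let $\theta_1,\dots,\theta_r\in[-a,3.3-a]$ be the non-zero eigenvalues of $A-a$. By (5.3),
$$\textstyle\sum\theta_i\equiv2a \pmod{\frac52}.$$

Suppose $\lambda=a$. Then $a>0$, the space $V$ is negative definite, and all $\theta_i$ are negative.

- For $r=0$, the congruence fails.
- For $r=1$, (5.1) gives $\theta_1=-\frac52$ and $a=3$, and the congruence fails.
- For $r=2$, we have $\theta_1+\theta_2\ge-4$, using the congruence if $a=3$. So $\theta_1\theta_2\le4$, contradicting Lemma 5.1.

Suppose $\lambda>a$. Then $\alpha\in V_{\mathbb R}$, and one $\theta_i$ is positive.

- For $r=3$, we have $|\prod\theta_i|\le2.3^3$ if $a\ge1$. If $a=0$, the sum is at most $7.5$, so the product is at most $2.5^3$. Both bounds are below $16$, contradicting Lemma 5.1.
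- For $r=2$, we likewise get $|\theta_1\theta_2|\le2.5^2<8$, contradicting Lemma 5.1.
- For $r=1$, (5.1) gives $\theta_1=2$, and the congruence gives $a=1$. By (5.2), $\Sigma^2=3$ and $c_2\cdot\Sigma=30$. This contradicts Wu's formula $\Sigma^2\equiv c_2\cdot\Sigma\pmod2$. ∎

### 5.3. Planes of small degree

Call a plane in $X$ *small* if its lines have $L$-degree at most $3$. Part (3) below adapts Rieß's use of the two sides of a Mukai flop [Rie19, §3].

**Lemma 5.6.** *Assume $\ell\ge10$.*

1. *Small planes are pairwise disjoint.*
2. *Every irreducible curve of $L$-degree at most $3$ lies in a small plane.*
3. *Let $P$ be a small plane whose lines have degree $k$, and let $x\in P$. There are a rational number $\nu$ with $4<k+2\nu<5$, an integer $M$, and two subsystems of $|ML|$ whose base ideals near $P$ are, up to integral closure,*
$$I_P^{M\nu}\qquad\text{and}\qquad I_P^{M\nu}\bigl(\mathfrak m_x^{M(k+\nu)}+I_P\bigr).$$

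*Proof.* Let $R$ be any wall class that is positive on the ample cone and has $k=(L,R)\le3$. Put
$$\alpha_y=L+\tfrac25(k-y)R .$$
Then $(\alpha_y,R)=y$ and $q(\alpha_0)\ge10$. For $|y|\le4.1$, the class $\alpha_y$ lies in the positive cone.

Let $R'$ be a wall class, $b=(R,R')$, and suppose $|b|\ge\frac92$. Lemma 5.2 gives
$$(\alpha_0,R')^2\ge4b^2-25>(\tfrac25\cdot4.1\,b)^2 .$$
So apart from $R^\perp$, the segment $|y|\le4.1$ meets only walls with $|b|=\frac12$.

The class $L$ is a positive combination of $\alpha_{4.1}$ and $\alpha_{-4.1}$. Perturbing the two summands, write $L=L_++L_-$ with rational classes on no wall. Put $\nu=-(L_-,R)$. Then $(L_+,R)=k+\nu$, and $k+2\nu$ is close to $4.1$.

Join an ample class near $L$ to $L_+$ and to $L_-$ by general segments. The second segment crosses $R^\perp$ once. Exactly one plane is flopped there, because two would be disjoint but have intersection number $3$ by (5.2). By Lemma 5.2, all other flops along the segments are disjoint from the planes with line class $\pm R$.

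Hence $X$ contains a unique plane $P$ with line class $R$. The class $L_+$ is ample on a model that agrees with $X$ near $P$. The class $L_-$ is ample on a model that agrees with the flop of $P$ near the dual plane.

For large and divisible $M$, the base ideal of $|ML_-|$ near $P$ is therefore $I_P^{M\nu}$, up to integral closure. The system $|ML_+|$ is free near $P$ and restricts onto $|\mathcal O_P(M(k+\nu))|$. Its sections vanishing on $P$ generate $I_P$ there. So the sections whose restriction to $P$ vanishes to order $M(k+\nu)$ at $x$ generate $\mathfrak m_x^{M(k+\nu)}+I_P$. Taking products proves (3).

For (1), suppose two line classes have $|b|\ge\frac92$. Then one of $R\pm R'$ has square at least $4$ and $L$-degree at most $6$ in absolute value. This contradicts the Hodge index inequality. So Lemma 5.2 gives disjointness.

For (2), let $\gamma$ be the class of the curve. The Hodge index inequality and (5.1) give $q(\gamma)\le-\frac52$. The hyperbolic distance $r$ from $L$ to $\gamma^\perp$ satisfies
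$$\sinh^2r=\frac{(L,\gamma)^2}{\ell\,|q(\gamma)|}.$$
So every wall $R^\perp$ meeting the shortest segment from $L$ to $\gamma^\perp$ has $|(L,R)|\le3$. A general class just beyond the end of this segment thus becomes ample after flopping small planes only. It is negative on the curve, which must therefore lie in one of them. ∎

## 6. Base point freeness on the remaining varieties

### 6.1. Case 1: $\ell\le8$

Suppose $L$ has a base point. Let $\mathcal X\to D$ be the local universal deformation of $(X,L)$, so that $\dim\mathcal X=24$. The sections of all multiples of $L$ extend to $\mathcal X$. So $L_t$ is big and nef for $t$ near $0$.

The classes excluded in the definition of "ordinary" define a locally finite union of hypersurfaces in $D$. None of them contains $0$. So we may assume that all $L_t$ are ordinary.

Since $h^0(L)\le21$, every component of the relative base locus has dimension at least $3$. By Proposition 1.1, the base locus in $X$ has dimension at most $2$. So there is a non-constant arc in $D$ through $0$ along which all $L_t$ have base points. Let $\eta_t$ denote the period along this arc.

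The real $(1,1)$-part of $\widetilde\Lambda$ at $t=0$ is spanned by isotropic vectors. By local Torelli, one of them, say $e_0$, satisfies $(e_0,\eta_t)\not\equiv0$. Rational isotropic vectors of $\widetilde\Lambda$ are dense among the real ones. For such a vector $e$ close to $e_0$, Hurwitz's theorem gives a small $t$ with $(e,\eta_t)=0$. Then $X_t$ is of moduli type, contradicting Proposition 4.1. ∎

### 6.2. Case 2: $\ell\ge10$

We follow Helmke's induction on log canonical centres [Hel97]. An extra ideal is carried along to deal with the small planes. Below, $\mathfrak c$ is a formal product of ideals and effective divisors with non-negative exponents.

**Lemma 6.1.** *Suppose $(X,\mathfrak c)$ is not klt at the generic point of a subvariety $Z\ni x$, and let $\mathfrak a\subset\mathfrak a'+I_Z$. If $(X,\mathfrak c\,\mathfrak a^t)$ is lc at $x$, then so is $(X,\mathfrak c\,\mathfrak a'^{\,t})$.*

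*Proof.* The multiplier ideal of $(\mathfrak c(\mathfrak a'+I_Z)^t)^{1-\varepsilon}$ is trivial at $x$. By the summation formula [JM08, Corollary 2], it is the sum of the multiplier ideals of $(\mathfrak c\,\mathfrak a'^{\,t-u}I_Z^u)^{1-\varepsilon}$ for $0\le u\le t$. So one summand is trivial at $x$. Letting $\varepsilon\to0$, the pair $(X,\mathfrak c\,\mathfrak a'^{\,t-u}I_Z^u)$ is lc at $x$ for some $u$. The assumption on $Z$ forces $u=0$. ∎

Fix $x\in X$. Suppose first that $x$ lies on a small plane $P$ with $k=0$, so that $\nu>2$. Take the first system of Lemma 5.6(3) with exponent $2/(M\nu)$. Its multiplier ideal equals $I_P$ near $P$. By Nadel vanishing, $H^0(L)\to H^0(\mathcal O_P)$ is surjective, so $x$ is not a base point.

If $x$ lies on a small plane $P$ with $k\ge1$, let $\mathfrak b$ be the base ideal of the second system. If $x$ lies on no small plane, put $P=\{x\}$ and $\nu=0$. By Lemma 5.6(2), the contraction defined by $L$ is then an isomorphism near $x$, so we can take $\mathfrak b=\mathfrak m_x$ near $x$. In both cases $\nu<2$, and near $x$, up to integral closure,
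$$\mathfrak b=I_P^{M\nu}(\mathfrak m_x^{M\nu'}+I_P),\qquad \nu+\nu'\ge4 .$$

A *state* is an effective $\mathbb Q$-divisor $D\sim_{\mathbb Q}cL$ with $0\le c<1$ such that $(X,D\cdot I_P^{(1-c)\nu})$ is lc at $x$. Let $Z$ be the minimal lc centre of this pair through $x$, with $Z=X$ if the pair is klt. Put $b=\operatorname{lct}_x((X,D);\mathfrak m_x)$.

**Lemma 6.2.** *If some state satisfies $Z\subset P$ and $b<4(1-c)$, then $x$ is not a base point.*

*Proof.* The pair $(X,D\cdot\mathfrak b^{(1-c)/M})$ is lc in a punctured neighbourhood of $x$. Suppose it were lc at $x$. Since $I_P\subset I_Z\subset\mathfrak m_x$, Lemma 6.1 would show that $(X,D\cdot\mathfrak m_x^{4(1-c)})$ is lc at $x$, contrary to assumption. So after lowering all exponents slightly, $x$ is an isolated zero of the multiplier ideal. Nadel vanishing concludes the proof. ∎

If $Z\not\subset P$, then $Z$ is also the minimal lc centre of $(X,D)$ through $x$. It lies in no small plane, by Lemma 5.6(1). Put $p=\dim Z$ and $m=\operatorname{mult}_xZ$.

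**Lemma 6.3.** *Suppose $Z\not\subset P$. Let $s$ be rational with $s(1-c)>b$ and $ms^p<L^p\cdot Z$. Then there is a state with $c'\ge c$, $Z'\subsetneq Z$ and $b'\le b-s(c'-c)$.*

*Proof.* The contraction defined by $L$ is an isomorphism at the generic point of $Z$. A dimension count gives, for $n\gg0$, a section of $nL$ that is non-zero on $Z$ and lies in $\mathfrak m_x^{ns}+I_Z$. Let $nG$ be its divisor.

Let $t\le1-c$ be maximal such that $(X,(D+tG)\cdot I_P^{(1-c-t)\nu})$ is lc at $x$, and put $D'=D+tG$. Lemma 6.1 gives $0\le b'\le b-st$; for $Z=X$ this is immediate. Hence $t<1-c$. By maximality, the new pair has an lc centre through $x$ inside $G$. As $Z$ is still an lc centre or equals $X$, we get $Z'\subset Z\cap G$. ∎

Start with $D=0$, so that $Z=X$ and $b=4$. Apply Lemma 6.3 as follows until $Z\subset P$.

*Dimension 4.* We have $L^4\ge300>4.16^4$, so take $s=4.16$. The new state satisfies
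$$c>0,\qquad b\le4-4.16\,c. \tag{6.1}$$

*Dimension 3.* Here $m\le4-b<4$ and $q(Z)\ge2$. We claim that $L^3\cdot Z=3\ell(L,Z)$ is at least $216$. Otherwise the Hodge index inequality leaves for $(\ell,(L,Z),q(Z))$ only
$$(10,5,2),\ (10,6,2),\ (10,7,2),\ (10,7,4),\ (12,5,2).$$
In each case $L-Z$ or $L-2Z$ is a non-zero class of square $0$ or $-2$, contradicting (5.1). Since $216>3\cdot4.16^3$, we can take $s=4.16$ again. This preserves (6.1).

*Dimension 2.* The surface $Z$ is normal with a rational singularity at $x$ [FG12, Theorem 7.2]. Its embedding dimension is at most $4$, so $m\le3$. Han's inequality [Han26, Theorem 1.6] states that $2\bar e_1\le(p-b)m$. Here $\bar e_1$ is the first normal Hilbert coefficient of $\mathcal O_{Z,x}$, which equals $m-1$ for a rational surface singularity. Thus $b\le2/m$.

By (6.1), $b/(1-c)\le4.16\,b/(b+0.16)$. Hence
$$m\Bigl(\frac b{1-c}\Bigr)^2<15,\ 26,\ 34\qquad\text{for } m=1,2,3 .$$
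If $Z$ is a plane, then $m=1$ and $L^2\cdot Z\ge16$. Otherwise $L^2\cdot Z\ge34$ by Proposition 5.3. So Lemma 6.3 applies with some $s<4$ slightly larger than $b/(1-c)$. The new state has $b'<4(1-c')$.

*Dimension 1.* The curve $Z$ is normal at $x$, and $L\cdot Z\ge4$ by Lemma 5.6(2). Take $s<4$ close to $4$. Again $b'<4(1-c')$.

Every state after the initial one satisfies $b<4(1-c)$. So Lemma 6.2 applies when the process stops. This completes the proofs of Theorems 3.4 and 1.2. ∎

## 7. Very ampleness

We now prove Theorem 1.4. Unigonal and hyperelliptic classes are primitive, so $mL$ is free for $m\ge2$. For an ample unigonal $L$, the bundle $L$ is not free, and $2L$ restricts to twice a principal polarization on the general fibre. So both bounds are optimal.

Let $L$ be ample and $m\ge3$. We use the following form of the Cayley–Bacharach theorem (compare [GH78]).

**Lemma 7.1.** *Let $Y$ be a projective Gorenstein scheme of dimension $n$ with trivial dualizing sheaf. Let $\Xi$ be a finite scheme cut out by $n$ sections of a line bundle $B$. Let $M$ be a line bundle with $H^i(M-iB)=0$ for $0<i<n$. If $\xi\subset\Xi$ imposes dependent conditions on $H^0(M)$, there is $u\in H^0(nB-M)$ with $u|_\Xi\ne0$ and $uI_\xi\subset I_\Xi$.*

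*Proof.* The Koszul complex embeds the cokernel of $H^0(M)\to H^0(M|_\Xi)$ into $H^n(M-nB)=H^0(nB-M)^\vee$. So every linear form on this cokernel is the residue pairing with some $u$. Apply this to a non-zero form that factors through $\xi$. ∎

### 7.1. Case 1: $L$ is free

The reduction to varieties of minimal degree is as in [MR20]. Put $R_j=H^0(jL)$ and $r=\dim R_1-1\ge5$.

For $j\ge4$, Green's duality [Gre84, Theorem 2.c.6] identifies the dual of $R_j/R_1R_{j-1}$ with $K_{r-4,5-j}(X,L)$. Its hypotheses hold by Kodaira vanishing and $H^3(\mathcal O_X)=0$. This Koszul group vanishes for $j\ge5$. For $j=4$ it vanishes unless the image $Y\subset\mathbb P^r$ of $X$ has minimal degree $r-3$ [Gre84, Theorem 3.c.1]. If it vanishes, then $R_m$ generates $\bigoplus_jR_{jm}$, and we are done. So assume $Y$ has minimal degree, and write $\ell=2d$.

Let $d\ge2$. Then $Y$ is a rational normal scroll, possibly a cone, of degree $(d^2+5d-2)/2>4(d-1)$. Some hyperplane therefore contains $d$ general rulings. So $L-dG$ is effective or zero for a non-zero movable class $G$, and $(L,G)\le2$. If $(L,G)=1$, then $L$ is unigonal. If $(L,G)=2$, then $L=dG$ and $q(G)=2/d$. Both are impossible.

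Let $d=1$, so that $Y\subset\mathbb P^5$ is a quadric. It suffices to treat $m=3$. By Torelli, $X$ has an antisymplectic involution $\iota$ with invariant lattice $\mathbb ZL$. It deforms to the covering involution of a double EPW sextic [Apo14, OG06]. So for a suitable linearization it acts trivially on $R_1$ and $R_2$.

Suppose $3L$ does not separate a subscheme $\xi$ of length two. Then neither do $L$ and $2L$. Let $W\subset R_1$ be spanned by four general sections vanishing on $\xi$, with zero scheme $\Xi$. Lemma 7.1 gives $u\in R_1\smallsetminus W$ with $uI_\xi\subset I_\Xi$.

The space $R_2/H^0(\mathcal O_Y(2))$ has dimension one. Choose a generator $w$ that vanishes on $\xi$. Then $uw$ is an invariant section of $I_\Xi(3L)$. Since $\iota$ acts by $-1$ on $H^2(\mathcal O_X)$, the Koszul complex shows that $uw\in WR_2$.

So $(u-s)w\in H^0(\mathcal O_Y(3))$ for some $s\in W$. Thus $w$ is a rational section of $\mathcal O_Y(2)$. It is regular because $X\to Y$ is finite and $Y$ is normal. This contradicts the choice of $w$.

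### 7.2. Case 2: $L=2H_0-\delta$

Put $M=3H_0-2\delta$. We first show that $M$ is nef. A wall meeting the open segment from $H_0$ to $M$ has a class $c-j\delta/2$ with $0<H_0\cdot c<\frac23j$. The Hodge index theorem gives $j^2-(H_0\cdot c)^2\le5$. Hence $j=2$, $H_0\cdot c=1$ and $c^2=0$, contradicting the freeness of $H_0$.

A non-zero isotropic class $f=c-j\delta$ in the closed positive cone satisfies $H_0\cdot c\ge2|j|$. So $(M,f)=3H_0\cdot c-4j\ge2$, with equality only for $f=H_0-\delta$. In particular, $M$ is not unigonal.

Suppose $M$ were hyperelliptic. Since $q(M)=10$, it would belong to the first case in the proof of Corollary 1.3. There would then be a wall class orthogonal to $M$ and to an isotropic class $f$ with $(M,f)=2$. This wall class would be orthogonal to $L=M-f$, which is impossible.

So $M$ is free, and by Corollary 1.3 so is $M+(m-3)L$. The bundle $3H_0$ is $2$-very ample by Knutsen's criterion [Knu01]: no curve $C$ satisfies $3H_0\cdot C\le C^2+3\le6$. Hence $3H_0-\delta$ is very ample [CG90]. Therefore so is
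$$mL=(3H_0-\delta)+\bigl(M+(m-3)L\bigr).$$

### 7.3. Case 3: $L=ke+F$

We first identify the fibration. The complement of $\langle e,F\rangle$ in $\widetilde\Lambda$ is $H^2(S,\mathbb Z)$ for a K3 surface $S$, on which we may take $v$ nef. An integral curve $C\subset S$ with $v\cdot C\le1$ would give a wall class $\operatorname{pr}C$ orthogonal to $L$. So all members of $|v|$ are integral curves of genus two.

By Torelli, $X$ is their relative compactified Jacobian of degree one, and $F$ is the theta divisor. For each fibre $J$, the Abel map identifies $\Theta=F|_J$ with the corresponding curve [AK80].

The surface $J$ is Gorenstein with trivial dualizing sheaf. Its Koszul complex in $X$ shows that $j\Theta$ has no higher cohomology for $j\ge1$. So $H^0(\Theta)$ is spanned by one section $\theta$. By Theorem 1.2, $j\Theta$ is free for $j\ge2$.

Since $L-e$ is big and nef, $H^0(mL)\to H^0(J,m\Theta)$ is surjective, and $mL-e$ is free by Corollary 1.3. It therefore suffices to separate a subscheme $\xi\subset J$ of length two by $|m\Theta|$.

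- Suppose $\xi\subset\Theta$. The restriction of $m\Theta$ to the integral genus two curve $\Theta$ has degree at least $6$, so it is very ample. Its sections lift to $J$.
- Suppose $\xi\cap\Theta$ has length one. Use a general section of $m\Theta$, together with $\theta$ times a general section of $(m-1)\Theta$.
- Suppose $\xi\cap\Theta=\emptyset$. It suffices that $2\Theta$ or $3\Theta$ separates $\xi$. If $2\Theta$ does not, two general members of $|2\Theta|$ through $\xi$ cut out a scheme $\Xi$ of length $8$ disjoint from $\Theta$. If $3\Theta$ did not separate $\xi$ either, Lemma 7.1 would give $\theta I_\xi\subset I_\Xi$. This is absurd, since $\theta$ is a unit on $\Xi$.

This completes the proof of Theorem 1.4. ∎

## References

- [AH25] D. Agostini, A. Höring, *Fixed divisors on hyperkähler manifolds*, arXiv:2511.11226.
- [AK80] A. Altman, S. Kleiman, *Compactifying the Picard scheme*, Adv. Math. 35 (1980).
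- [Apo14] A. Apostolov, *Moduli spaces of polarized irreducible symplectic manifolds are not necessarily connected*, Ann. Inst. Fourier 64 (2014).
- [BL+21] A. Bayer, M. Lahoz, E. Macrì, H. Nuer, A. Perry, P. Stellari, *Stability conditions in families*, Publ. Math. IHÉS 133 (2021).
- [BLMS23] A. Bayer, M. Lahoz, E. Macrì, P. Stellari, *Stability conditions on Kuznetsov components*, Ann. Sci. ÉNS 56 (2023).
- [BM14] A. Bayer, E. Macrì, *MMP for moduli of sheaves on K3s via wall-crossing*, Invent. Math. 198 (2014).
- [Bou01] S. Boucksom, *Le cône kählérien d'une variété hyperkählérienne*, C. R. Acad. Sci. Paris 333 (2001).
- [CG90] F. Catanese, L. Göttsche, *d-very-ample line bundles and embeddings of Hilbert schemes of 0-cycles*, Manuscripta Math. 68 (1990).
- [Deb18] O. Debarre, *Hyperkähler manifolds*, arXiv:1810.02087.
- [FG12] O. Fujino, Y. Gongyo, *On canonical bundle formulas and subadjunctions*, Michigan Math. J. 61 (2012).
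- [GH78] P. Griffiths, J. Harris, *Residues and zero-cycles on algebraic varieties*, Ann. of Math. 108 (1978).
- [Gre84] M. Green, *Koszul cohomology and the geometry of projective varieties*, J. Differential Geom. 19 (1984).
- [Han26] J. Han, *A linear bound for Fujita's freeness conjecture*, arXiv:2609.01574.
- [Hel97] S. Helmke, *On Fujita's conjecture*, Duke Math. J. 88 (1997).
- [HL10] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge, 2010.
- [HT09] B. Hassett, Y. Tschinkel, *Moving and ample cones of holomorphic symplectic fourfolds*, GAFA 19 (2009).
- [Huy17] D. Huybrechts, *The K3 category of a cubic fourfold*, Compos. Math. 153 (2017).
- [JM08] S.-Y. Jow, E. Miller, *Multiplier ideals of sums via cellular resolutions*, Math. Res. Lett. 15 (2008).
- [Kaw97] Y. Kawamata, *On Fujita's freeness conjecture for 3-folds and 4-folds*, Math. Ann. 308 (1997).
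- [KM09] A. Kuznetsov, D. Markushevich, *Symplectic structures on moduli spaces of sheaves via the Atiyah class*, J. Geom. Phys. 59 (2009).
- [Knu01] A. L. Knutsen, *On kth-order embeddings of K3 surfaces and Enriques surfaces*, Manuscripta Math. 104 (2001).
- [Laz10] R. Laza, *The moduli space of cubic fourfolds via the period map*, Ann. of Math. 172 (2010).
- [Loo09] E. Looijenga, *The period map for cubic fourfolds*, Invent. Math. 177 (2009).
- [Mar11] E. Markman, *A survey of Torelli and monodromy results for holomorphic-symplectic varieties*, Springer Proc. Math. 8 (2011).
- [Mat17] D. Matsushita, *On isotropic divisors on irreducible symplectic manifolds*, Adv. Stud. Pure Math. 74 (2017).
- [May72] A. Mayer, *Families of K-3 surfaces*, Nagoya Math. J. 48 (1972).
- [Mon15] G. Mongardi, *A note on the Kähler and Mori cones of hyperkähler manifolds*, Asian J. Math. 19 (2015).
- [MR20] J. Mukherjee, D. Raychaudhury, *Remarks on projective normality for certain Calabi–Yau and hyperkähler varieties*, J. Pure Appl. Algebra 224 (2020).
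- [OG06] K. O'Grady, *Irreducible symplectic 4-folds and Eisenbud–Popescu–Walter sextics*, Duke Math. J. 134 (2006).
- [Pil26] A. Pilastro, *On Fujita's conjecture for a general hyperkähler manifold in the standard series of examples*, arXiv:2602.12439.
- [Rie18] U. Rieß, *Base divisors of big and nef line bundles on irreducible symplectic varieties*, arXiv:1807.05192.
- [Rie19] U. Rieß, *On the non-divisorial base locus of big and nef line bundles on K3^[2]-type varieties*, arXiv:1901.08037.
- [SD74] B. Saint-Donat, *Projective models of K-3 surfaces*, Amer. J. Math. 96 (1974).
- [Var22] M. Varesco, *Towards generic base-point-freeness for hyperkähler manifolds of generalized Kummer type*, arXiv:2211.11485.
- [Ver95] M. Verbitsky, *Tri-analytic subvarieties of hyperkaehler manifolds*, GAFA 5 (1995).
- [WW03] J. Wierzba, J. Wiśniewski, *Small contractions of symplectic 4-folds*, Duke Math. J. 120 (2003).
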